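# Tight bounds for the edge expansion and the bisection width of regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** The best edge expansion of large $d$-regular graphs is shown to be $d/2-P_*\sqrt d+o(\sqrt d)$, where $P_*\approx0.7632$ is the ground state energy of the Sherrington–Kirkpatrick model. Thus random regular graphs are optimal to second order among all regular graphs, with no restriction on short cycles. We also show that the optimal error of a cut sparsifier of the complete graph, with average degree $d$ and unchanged total weight, is $(2P_*+o(1))/\sqrt d$.

The proofs use two interpolations. The first runs on an arbitrary weighted graph and produces a light bisection. The second runs on the random regular ensemble and controls all cuts at once. To identify the constant we use Lopatto's recent theorem on the support of the Parisi measure.

## 1 Introduction

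The quality of an expander can be measured by its eigenvalues or by its cuts. The extremal problem for eigenvalues is well understood. No large $d$-regular graph has second eigenvalue much below $2\sqrt{d-1}$ [21], and random regular graphs attain this value [10].

Less is known about cuts. Let $h(G)$ be the edge expansion of $G$, and let $i(d)$ be the upper limit, as $n\to\infty$, of its maximum over $d$-regular graphs with $n$ vertices. Bollobás [5] and Alon [2] proved that
$$\frac d2-\sqrt{d\log2}\ \le\ i(d)\ \le\ \frac d2-\frac{3}{16\sqrt2}\sqrt d .$$
Dembo, Montanari and Sen [7] showed that the bisections of random regular graphs are governed by the constant $P_*$. El Alaoui, Montanari and Sellke [8] matched this constant on locally tree-like graphs, under a no-overlap-gap hypothesis on the Parisi measure. Their algorithm relies on the independence of messages on a tree. To our knowledge, it has remained open whether graphs with many short cycles can expand better than random ones. On few vertices they can, see Section 6.4.

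We prove that on many vertices they cannot:
$$i(d)=\frac d2-P_*\sqrt d+o(\sqrt d).$$
The upper bound extends to irregular and weighted graphs, and has a counterpart for the maximum cut of graphs without short odd cycles. In the other direction, we show that a random regular graph approximates every cut of the complete graph with relative error $(2P_*+o(1))/\sqrt d$. This lowers the constant $2\sqrt{2/\pi}$ of Chen, Shi and Trevisan [6] to its optimal value.

The interpolation on the random regular ensemble draws on Montanari's bound for sparse graph codes [19], which builds on work of Guerra [12] and of Franz and Leone [9]. There a code is joined by a continuous path to a system of independent bits, each observed through an effective channel. The quantity of interest becomes a trial functional of that channel plus the integral of a remainder of known sign. For random regular graphs we remove edges one at a time, keep track of the free sockets as in [19], and compensate with Gaussian couplings. For a fixed graph there is no ensemble to average over. We use a sum rule of similar form and give every vertex the same effective channel, but we correlate the noises of different vertices. The remainder is then controlled because edge weights are non-negative.

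Several other ingredients are borrowed. The optimal channel is the martingale of [20], and building a configuration from small correlated increments goes back to Subag [24], see also [16]. Test vectors made from walks are standard in Alon–Boppana bounds [21, 13], and vector rounding was applied to Alon's theorem in [22]. Comparisons between sparse and Gaussian models appear in [7, 14]. The new step is a choice of correlations that adapts to the current state and works on every graph, together with a dichotomy that replaces the girth assumption.

Section 2 fixes notation and states the results we quote. Section 3 introduces effective channels and walk vectors. Section 4 states the main result and proves the part on arbitrary graphs, and Section 5 treats random regular graphs. Applications are in Section 6 and open questions in Section 7. The Appendices contain the calculations.

## 2 Graphs and cuts

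### 2.1 Weighted graphs

A weighted graph on $[n]$ is a symmetric matrix $W$ with non-negative entries and zero diagonal. Its edges are the pairs with $W_{ij}>0$. Degrees, distances and cycles refer to this edge set. Put
$$|W|=\sum_{i<j}W_{ij},\qquad \mathrm{cut}(S)=\sum_{i\in S,\,j\notin S}W_{ij},\qquad \mathcal E_W(\sigma)=\sum_{i<j}W_{ij}\sigma_i\sigma_j .$$
For $\sigma\in\{\pm1\}^n$, the set $\{i:\sigma_i=1\}$ has cut $(|W|-\mathcal E_W(\sigma))/2$. The bisection width $\mathrm{bw}(W)$ is the smallest cut with $|S|=\lfloor n/2\rfloor$, and $\mathrm{mc}(W)$ is the largest cut.

**Definition 1.** Let $s_i=(\sum_jW_{ij}^2)^{1/2}$ and $s(W)=\sum_is_i$. The graph is *$\eta$-diffuse* if $W_{ij}\le\eta s_i$ for all $i,j$. A random $\sigma\in\{\pm1\}^n$ is *$L$-local* if $\mathbb E\sigma_i=0$ and $\mathbb E\sigma_i\sigma_j\ge0$ for all $i,j$, and $\mathbb E\sigma_i\sigma_j=0$ whenever $\mathrm{dist}(i,j)>2L$.

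An unweighted graph with degrees $d_i\ge d_0$ has $s_i=\sqrt{d_i}$ and is $d_0^{-1/2}$-diffuse. Isolated vertices always receive independent uniform signs, and are left out of the constructions below.

### 2.2 Regular graphs

For a $d$-regular graph let
$$h(G)=\min_{0<|S|\le n/2}\frac{\mathrm{cut}(S)}{|S|},\qquad \lambda_{\rm c}(G)=\max_{0<|S|\le n/2}\Big|\,d-\frac{n\,\mathrm{cut}(S)}{|S|\,(n-|S|)}\Big| .$$
The second quantity is the analogue for cuts of the nontrivial spectral radius.

In the *standard ensemble* each vertex has $d$ sockets. The $dn$ sockets are listed in uniformly random order, and consecutive pairs form the $m=dn/2$ edges. Conditioned on being simple, the result is a uniform $d$-regular graph. For fixed $d$ and $g$, the probability of being simple with girth larger than $g$ stays bounded away from zero [26]. "With high probability" refers to $n\to\infty$ at fixed $d$, with $dn$ even.

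### 2.3 The Gaussian model

For $y\in\mathbb R^n$ let $H(y)=(2n)^{-1/2}\sum_{i,j}g_{ij}y_iy_j$, with independent standard Gaussians $g_{ij}$. Its covariance is $nR^2/2$, where $R=y\cdot y'/n$. By definition,
$$P_*=\lim_{n\to\infty}\frac1n\,\mathbb E\max_{\sigma\in\{\pm1\}^n}H(\sigma).$$
The proofs use only the classical bounds $2/\pi\le P_*\le\sqrt{2/\pi}$ on its value [1, 12].

Given $\beta>0$ and a probability measure $\zeta$ on $[0,1]$, put $\gamma(t)=\beta\zeta([0,t])$ and let $\Phi$ solve
$$\Phi_t+\tfrac12\big(\Phi_{xx}+\gamma(t)\Phi_x^2\big)=0,\qquad \Phi(1,x)=\beta^{-1}\log(2\cosh\beta x).\tag{1}$$
We quote three facts.

**(F1)** [12, 25] For all $n,\beta,\zeta$ and $h\in\mathbb R$,
$$\frac1{\beta n}\,\mathbb E\log\sum_\sigma e^{\beta H(\sigma)+\beta h\sum_i\sigma_i}\le\Phi(0,h)-\frac12\int_0^1t\gamma(t)\,dt .$$
For $h=0$, the minimum $P_\beta$ of the right side over $\zeta$ is the limit of the left side. In particular $P_*\le P_\beta\le P_*+\beta^{-1}\log2$.

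**(F2)** [4, 15] The function $\Phi$ is even and convex in $x$, with $|\Phi_x|\le1$. Its $x$-derivatives are bounded, continuous, and Lipschitz in $t$. The minimizer $\zeta_\beta$ in (F1) is unique. If $\zeta=\zeta_\beta$, $X_0=0$ and $dX_t=\gamma(t)\Phi_x(t,X_t)\,dt+dB_t$, then $\mathbb E\,\Phi_x(t,X_t)^2=t$ for every $t$ in the support of $\zeta_\beta$.

**(F3)** [17] For every $\beta>1$, the support of $\zeta_\beta$ is an interval $[0,q_\beta]$.

The last fact is the hypothesis of [20], proved in a 2026 preprint. It is used only in Appendix A. Theorem 2 and the explicit bound of Section 6.1 use none of (F1)–(F3).

## 3 Effective channels and walk vectors

An effective channel describes how the bias of one bit evolves under Gaussian noise.

**Definition 2.** Let $b$ and $u\ge0$ be bounded Borel functions on $[0,T]\times\mathbb R$, continuously differentiable in $x$ with bounded derivatives. For a Brownian motion $B$, define
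$$dX_t=b(t,X_t)\,dt+dB_t,\quad X_0=0,\qquad M_t=\int_0^tu(s,X_s)\,dB_s .\tag{2}$$
The channel $(T,b,u)$ is *admissible* if $|M_T|\le1$ almost surely and $\mathbb E\,u(t,X_t)^2=1$ for all $t\le T$. Its *trial energy* is
$$\phi=\int_0^T\mathbb E\,u(t,X_t)\,dt .$$

Note that $\phi\le T=\mathbb EM_T^2\le1$. The following is proved in Appendix A. It is essentially the calculation of [20].

**Proposition 1.** For every $\beta>1$ there is an admissible channel with $\phi\ge P_*-1/\beta$.

**Lemma 1.** For an admissible channel there is a constant $K$ such that, for every $t\le T$,
$$u(t,X_t)^2=1+\int_0^t\xi_{t,s}\,dB_s ,$$
where $s\mapsto\xi_{t,s}$ is adapted to $B$ and $|\xi_{t,s}|\le K$.

*Proof.* By the Clark–Ocone formula, $\xi_{t,s}$ is the conditional expectation, given $(B_r)_{r\le s}$, of $2(uu_x)(t,X_t)\exp\int_s^tb_x(r,X_r)\,dr$. This variable is bounded. $\square$

The noises of different vertices will be correlated through the following vectors.

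**Definition 3.** For $a\in(0,\infty)^n$ and an integer $L\ge2$, let
$$Q^a_{ij}=\frac{W_{ij}^2a_j^2}{\sum_kW_{ik}^2a_k^2},\qquad f^{a,L}_i(r)=\Big(\frac1L\sum_{\ell=0}^{L-1}\big[(Q^a)^\ell\big]_{ir}\Big)^{1/2},\qquad \rho^{a,L}_{ij}=\sum_rf^{a,L}_i(r)f^{a,L}_j(r).$$
When $a\equiv1$ we write $\bar Q$, $\bar f^L$ and $\bar\rho^L$.

Since $Q^a$ is a stochastic matrix, $f_i^{a,L}$ is a unit vector. It is non-negative and supported within distance $L-1$ of $i$.

**Lemma 2.** For every weighted graph the following hold.

1. If $Q_*$ is the largest entry of $Q^a$, then for $i\ne j$
$$\rho^{a,L}_{ij}\ge\frac{1+(L-2)(1-Q_*)}{L}\Big(\sqrt{Q^a_{ij}}+\sqrt{Q^a_{ji}}\Big).$$
2. If $\max a\le A\min a$, then $Q^a_{ij}\le A^2\bar Q_{ij}$ and $\rho^{a,L}_{ij}\le A^{2L}\bar\rho^L_{ij}$.
3. For every $i$, $\ \sum_{j,k}\bar Q_{ij}\bar Q_{ik}\,\bar\rho^L_{jk}\le2\sum_j\bar Q_{ij}\,\bar\rho^{L+1}_{ij}$.

The proof is in Appendix B. By point 1, cycles cannot push the correlation along an edge much below its value on a tree. By point 3, the neighbors of a vertex can be strongly correlated with each other only if they are strongly correlated with that vertex.

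We will also use *Gaussian rounding* [11]. If $v_1,\dots,v_n$ are unit vectors, $g$ is a standard Gaussian vector and $\sigma_i=\mathrm{sign}(v_i\cdot g)$, then
$$\mathbb E\sigma_i\sigma_j=\tfrac2\pi\arcsin(v_i\cdot v_j).\tag{3}$$

## 4 Main result and proof for arbitrary graphs

**Theorem 1.** For every $\varepsilon>0$ there are constants $d_0$ and $C$ such that points 1 and 2 hold for every simple graph $G=([n],E)$ with degrees $d_0\le d_i\le\Delta$.

1. If $n\ge\Delta^C$, then
$$\mathrm{bw}(G)\le\frac{|E|}2-\frac{P_*-\varepsilon}2\sum_i\sqrt{d_i}.$$
2. If $G$ has no odd cycle of length at most $C$, then
$$\mathrm{mc}(G)\ge\frac{|E|}2+\frac{P_*-\varepsilon}2\sum_i\sqrt{d_i}.$$

Moreover, there is an absolute constant $C_0$ with the following property.

3. For every $d\ge3$, a uniformly random $d$-regular graph satisfies, with high probability,
$$\lambda_{\rm c}(G)\le2P_*\sqrt d+C_0d^{1/3}.$$

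Point 3 shows that the constant $P_*$ in points 1 and 2 is optimal. Indeed, $\mathrm{bw}(G)\ge(d-\lambda_{\rm c})\lfloor n^2/4\rfloor/n$ and $\mathrm{mc}(G)\le(d+\lambda_{\rm c})n/4$, and the girth exceeds $C$ with probability bounded away from zero.

Points 1 and 2 come from a bound valid for every admissible channel.

**Theorem 2.** Fix an admissible channel with trial energy $\phi$, and $0<\varepsilon<1$. There are $L$ and $\eta>0$ such that every $\eta$-diffuse weighted graph carries an $L$-local $\sigma$ with
$$\mathbb E\,\mathcal E_W(\sigma)\ge(\phi-\varepsilon)\,s(W).$$
If $W$ has no odd cycle of length at most $2L+1$, there is also a random $\sigma'\in\{\pm1\}^n$ with $-\mathbb E\,\mathcal E_W(\sigma')\ge(\phi-\varepsilon)\,s(W)$.

*Proof.* Fix an integer $L\ge4/\varepsilon$, and put $\delta=1/L$ and $A=1+L\sup u$. With $K$ as in Lemma 1, choose $\eta$ so that
$$A^2\eta^2+KA^L\sqrt{8\eta}\le\varepsilon/2 .\tag{4}$$

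*The dichotomy.* Suppose first that $\sum_{i<j}W_{ij}\bar\rho^{L+1}_{ij}\ge2s(W)$. Gaussian rounding of the vectors $\bar f_i^{L+1}$ gives an $L$-local $\sigma$. By (3), $\mathbb E\,\mathcal E_W(\sigma)\ge\frac4\pi s(W)\ge\phi\,s(W)$, as required.

From now on assume the opposite inequality, and set $\theta_i=\sum_j\bar Q_{ij}\bar\rho^{L+1}_{ij}$. Since $s_i\bar Q_{ij}=W_{ij}^2/s_i\le\eta W_{ij}$, we have
$$\sum_is_i\theta_i\le4\eta\,s(W).\tag{5}$$

*The interpolating system.* Let $Z$ be a standard Brownian motion in $\mathbb R^n$. Write $u_i=u(t,X_i(t))$ and $a_i=u_i+\delta$, and solve, from $X(0)=0$,
$$dX_i=b(t,X_i)\,dt+dB_i,\qquad dB_i=\sum_rf_i^{a,L}(r)\,dZ_r .$$
The vector $a$ stays in $[\delta,A\delta]^n$. On this compact set each coefficient $f_i^{a,L}(r)$ is either identically zero or smooth and positive. The system therefore has Lipschitz coefficients and a unique strong solution.

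Because $f_i^{a,L}$ is a unit vector, each $B_i$ is a Brownian motion in the filtration of $Z$, and $d\langle B_i,B_j\rangle=\rho_{ij}^{a,L}\,dt$. Hence each pair $(X_i,M_i)$, with $M_i(t)=\int_0^tu_i\,dB_i$, has exactly the law (2), whatever the graph. In particular $|M_i(T)|\le1$.

Given $Z$, draw independent signs $\sigma_i$ with means $M_i(T)$. For $i\ne j$,
$$\mathbb E\sigma_i\sigma_j=\int_0^T\mathbb E\big[u_iu_j\rho_{ij}^{a,L}\big]\,dt .$$
So $\sigma$ is $L$-local, and we obtain the sum rule
$$\mathbb E\,\mathcal E_W(\sigma)=\phi\,s(W)+\int_0^T\mathcal R(t)\,dt,\qquad \mathcal R(t)=\mathbb E\Big[\sum_{i<j}W_{ij}u_iu_j\rho^{a,L}_{ij}-\sum_is_iu_i\Big].\tag{6}$$
Since $T\le1$, it remains to prove that $\mathcal R(t)\ge-\varepsilon s(W)$.

*The remainder.* Let $U_i=\sum_j\bar Q_{ij}u_j^2$, so that $\mathbb EU_i=1$. By Lemma 2(2), $Q_*\le A^2\eta^2$. The prefactor in Lemma 2(1) is therefore at least $\kappa=1-1/L-A^2\eta^2\in(0,1)$, and
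$$\sum_{i<j}W_{ij}u_iu_j\rho^{a,L}_{ij}\ \ge\ \kappa\sum_iu_i\,\frac{\sum_jW_{ij}^2u_ja_j}{(\sum_kW_{ik}^2a_k^2)^{1/2}}\ \ge\ \kappa\sum_is_iu_i\,\frac{U_i}{\sqrt{U_i}+\delta}.$$
The second step uses $a_j\ge u_j$ in the numerator and Minkowski's inequality in the denominator. The last fraction is at least $\sqrt{U_i}-\delta\ge1-\delta-|U_i-1|$. Since $\mathbb Eu_i\le1$ and $\mathbb Eu_i^2=1$, the Cauchy–Schwarz inequality gives
$$\mathcal R(t)\ge-(1-\kappa+\delta)\,s(W)-\sum_is_i\sqrt{\mathrm{Var}\,U_i}.\tag{7}$$

Apply Lemma 1 at vertices $j$ and $k$, possibly equal, and then Lemma 2(2):
$$|\mathrm{Cov}(u_j^2,u_k^2)|\le K^2\int_0^t\mathbb E\rho^{a,L}_{jk}\,ds\le K^2A^{2L}\bar\rho^L_{jk}.$$
Lemma 2(3) now yields $\mathrm{Var}\,U_i\le2K^2A^{2L}\theta_i$. By (5) and Cauchy–Schwarz,
$$\sum_is_i\sqrt{\mathrm{Var}\,U_i}\le KA^L\sqrt{8\eta}\;s(W).$$
Together with (4) and (7), this proves $\mathcal R(t)\ge-\varepsilon s(W)$.

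*No short odd cycles.* Multiply coordinate $r$ of the vector attached to $i$ by $(-1)^{\mathrm{dist}(i,r)}$, in both cases of the dichotomy. If $i,j$ are adjacent and both lie within distance $L$ of $r$, their distances to $r$ differ by one. Otherwise there would be an odd closed walk, and hence an odd cycle, of length at most $2L+1$. So inner products along edges change sign, and no inner product grows in absolute value. The same estimates then apply to $-\mathcal E_W$. $\square$

A local configuration is easily balanced.

**Lemma 3.** Let $W$ have row sums at most $D$. Let $W'$ be obtained from $W$ by deleting edges, and have degrees at most $\Delta$, where $\Delta\ge2$. If $\sigma$ is $L$-local for $W'$, then
$$\mathrm{bw}(W)\le\tfrac12\Big(|W|-\mathbb E\,\mathcal E_{W'}(\sigma)+D\sqrt{n\Delta^{2L+1}}\Big).$$

*Proof.* All correlations are non-negative, so $\mathbb E\,\mathcal E_W(\sigma)\ge\mathbb E\,\mathcal E_{W'}(\sigma)$. A ball of radius $2L$ in $W'$ has at most $\Delta^{2L+1}$ vertices, so $\mathbb E(\sum_i\sigma_i)^2\le n\Delta^{2L+1}$. Changing at most $|\sum_i\sigma_i|/2$ signs produces a bisection, and each change alters the cut by at most $D$. $\square$

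*Proof of Theorem 1, points 1 and 2.* Assume $\varepsilon<1$. By Proposition 1, choose a channel with $\phi\ge P_*-\varepsilon/3$, and apply Theorem 2 with $\varepsilon/3$. Take $C=2L+3$ and $d_0\ge\max(\eta^{-2},9\varepsilon^{-2})$. Point 2 is immediate. For point 1, use Lemma 3 with $W'=W$ and $D=\Delta$. Its error term satisfies $\sqrt{n\Delta^{2L+3}}\le n\le(\varepsilon/3)\sum_i\sqrt{d_i}$. $\square$

## 5 Proof for random regular graphs

It suffices to prove point 3 in the standard ensemble. Since $\lambda_{\rm c}\le d$, we may assume $d\ge2^{10}$. For $|S|=\alpha n\le n/2$ put
$$y(S)=\frac{\mathbf 1_S-\alpha}{\sqrt{\alpha(1-\alpha)}},\qquad \mathcal Y_\alpha=\{y(S):|S|=\alpha n\}.$$
These vectors satisfy $\sum_iy_i=0$, $\sum_iy_i^2=n$ and $|y_i|\le\alpha^{-1/2}$. Let $(i_r,j_r)$, $r\le m$, be the edges, and let $e(S)$ be the number of edges inside $S$. From $\mathrm{cut}(S)=d|S|-2e(S)$ we get
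$$d-\frac{n\,\mathrm{cut}(S)}{|S|(n-|S|)}=\frac2n\sum_{r\le m}y_{i_r}y_{j_r}=\frac{2e(S)-\alpha^2dn}{\alpha(1-\alpha)n}.\tag{8}$$

Let $\alpha_0=10^{-5}$. Appendix D shows that, with high probability, (8) is at most $\sqrt d+2/n$ in absolute value for all sets with $\alpha\le\alpha_0$. This is less than $2P_*\sqrt d$.

For $\alpha\in[\alpha_0,1/2]$ we interpolate. Fix a sign $\pm$, let $H^{(1)},\dots,H^{(m)}$ be independent copies of $H$, and define for $0\le t\le m$
$$H_t(y)=\pm\frac1{\sqrt d}\sum_{r\le t}y_{i_r}y_{j_r}+\frac1{\sqrt m}\sum_{r>t}H^{(r)}(y),\qquad \psi(t)=\mathbb E\log\sum_{y\in\mathcal Y_\alpha}e^{\beta H_t(y)} .$$
At $t=m$ we have the graph, and at $t=0$ the Gaussian model. Appendix C shows that, for $\beta=d^{1/6}$,
$$|\psi(m)-\psi(0)|=O(n\beta d^{-1/6}),\tag{9}$$
with an absolute constant. Moreover, $\psi(t)/\beta$ is within $n\beta^{-1}\log2$ of $\mathbb E\max_yH_t(y)$. Therefore
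$$\mathbb E\max_{y\in\mathcal Y_\alpha}\Big(\pm\sum_ry_{i_r}y_{j_r}\Big)\le\sqrt d\;\mathbb E\max_{y\in\mathcal Y_\alpha}H(y)+O(nd^{1/3}).\tag{10}$$

The next lemma says that unbalanced cuts are no worse than balanced ones.

**Lemma 4.** For all $n$ and $0<\alpha\le1/2$ with $\alpha n$ an integer, $\mathbb E\max_{y\in\mathcal Y_\alpha}H(y)\le P_*n$.

*Proof.* Suppose $\alpha\le1/10$. Each $H(y)$ has variance $n/2$, and $\log|\mathcal Y_\alpha|\le0.33n$. The expected maximum is thus at most $\sqrt{0.33}\,n<2n/\pi$.

Suppose $\alpha\ge1/10$. Put $\mu=2\alpha-1$ and $v=\sqrt{1-\mu^2}\ge3/5$. Then $y=(\sigma-\mu)/v$, where $\sigma$ ranges over the set $\Sigma_\mu$ of sign vectors with average $\mu$. If $\sigma,\sigma'$ have overlap $R$, then $y,y'$ have overlap $R_y=(R-\mu^2)/v^2$. We have $1-R_y=(1-R)/v^2$ and $R_y\le R$, so
$$\mathbb E\big(H(y)-H(y')\big)^2=n(1-R_y^2)\le\frac{n(1-R^2)}{v^2}=\frac{\mathbb E\big(H(\sigma)-H(\sigma')\big)^2}{v^2}.$$
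By the Sudakov–Fernique inequality, $\mathbb E\max_{\mathcal Y_\alpha}H\le v^{-1}\mathbb E\max_{\Sigma_\mu}H$.

Appendix A shows that, for $\zeta=\zeta_\beta$ and $\beta>1$,
$$\Phi(0,h)\le\Phi(0,0)+h^2/2\qquad\text{for all }h.\tag{11}$$
Apply Guerra's bound (F1) with $h=\mu$ and keep only the terms $\sigma\in\Sigma_\mu$. This gives $n^{-1}\mathbb E\max_{\Sigma_\mu}H+\mu^2\le P_\beta+\mu^2/2$. Letting $\beta\to\infty$,
$$\frac1n\,\mathbb E\max_{\mathcal Y_\alpha}H\le\frac{P_*-\mu^2/2}{v}.$$
The right side is at most $P_*$ when $1+v\ge2P_*$. This holds because $2P_*\le2\sqrt{2/\pi}<8/5$. $\square$

Switching two edges changes the maximum on the left of (10) by at most $4/\alpha_0$. By Azuma's inequality for random pairings [26], this maximum exceeds its mean by $nd^{1/3}$ with probability at most $2\exp(-cnd^{-1/3})$, where $c>0$ is absolute. A union bound over the two signs and the sizes of $S$, together with (8), (10) and Lemma 4, proves point 3. $\square$

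## 6 Examples and applications

### 6.1 A bound without spin glasses

Apply Gaussian rounding to the vectors $\bar f_i^L$. Since $\sum_{i,j}W_{ij}\bar Q_{ij}^{1/2}=s(W)$, Lemma 2(1) gives an $L$-local $\sigma$ with
$$\mathbb E\,\mathcal E_W(\sigma)\ge\frac2\pi\cdot\frac{1+(L-2)(1-\eta^2)}L\,s(W)\tag{12}$$
on every $\eta$-diffuse graph. For large $L$ this proves Theorem 1(1) with $2/\pi$ in place of $P_*$, extending a bound known for large girth [18]. For $L=2$ it gives $s(W)/\pi$ on every weighted graph, since every graph is $1$-diffuse.

### 6.2 Edge expansion

**Corollary 1.** As $d\to\infty$,
$$i(d)=\frac d2-(P_*+o(1))\sqrt d,\qquad \liminf_{n\to\infty}\,\min_G\lambda_{\rm c}(G)=(2P_*+o(1))\sqrt d,$$
where the minimum is over $d$-regular graphs with $n$ vertices.

*Proof.* For every such graph, $\frac12(d-\lambda_{\rm c}(G))\le h(G)\le\mathrm{bw}(G)/\lfloor n/2\rfloor$. Theorem 1(1) bounds the right side from above for all large graphs. Theorem 1(3) bounds the left side from below for random ones. $\square$

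### 6.3 Cut sparsifiers

Give each edge of the complete graph weight $1/n$. Let $\epsilon(n,d)$ be the least $\epsilon$ for which some weighted graph $W$, with at most $dn/2$ edges and the same total weight $|W|=(n-1)/2$, satisfies
$$\Big|\mathrm{cut}(S)-\frac{|S|(n-|S|)}n\Big|\le\epsilon\,\frac{|S|(n-|S|)}n\qquad\text{for all }S .$$

**Corollary 2.** Both $\liminf_n\epsilon(n,d)$ and $\limsup_n\epsilon(n,d)$ equal $(2P_*+o(1))/\sqrt d$ as $d\to\infty$.

*Proof.* For the upper bound, apply Theorem 1(3) to a random regular graph of degree $2\lfloor d/2\rfloor$ with equal weights.

For the lower bound, fix a small $\tau>0$, then a large $d$, and let $n\to\infty$. We may assume $\epsilon\le2/\sqrt d$. Singleton cuts show that all row sums are at most $1+\epsilon\le2$. Also $\mathrm{bw}(W)\ge(1-\epsilon)n/4-o(n)$. By Lemma 3,
$$\mathbb E\,\mathcal E_{W'}(\sigma)\le\epsilon n/2+o(n)\tag{13}$$
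whenever $W'$ is a subgraph of $W$, $\sigma$ is $L$-local for $W'$, and both $L$ and the degrees of $W'$ are bounded independently of $n$. We prune $W$ in three steps.

First, delete the edges lighter than $\tau/d$. This removes weight at most $\tau n/2$, and leaves a graph $W_1$ with degrees at most $2d/\tau$. By (12) with $L=2$ and (13), $s(W_1)\le4n/\sqrt d$ for large $n$.

Second, delete the edges heavier than $1/(\tau^2d)$. At vertex $i$ they carry weight at most $\min(2,\tau^2ds_i^2)\le\tau\sqrt{2d}\,s_i$, with $s_i$ computed in $W_1$. This removes weight at most $3\tau n$ in total.

Third, repeatedly delete all edges at a vertex whose current row sum lies in $(0,\tau)$. This removes weight at most $\tau n$.

The remaining graph $W'$ has row sums $D_i$ with $\sum_iD_i\ge(1-10\tau)n$. Each non-isolated vertex has $s_i^2\ge\tau^2/d$, so $W'$ is $(\tau^3\sqrt d)^{-1}$-diffuse. If $d_i$ denotes the degree in $W'$, then $s_i\ge D_i/\sqrt{d_i}$. Hölder's inequality gives
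$$(1-10\tau)n\le s(W')^{2/3}\Big(\sum_iD_id_i\Big)^{1/3}\le s(W')^{2/3}\big((1+\epsilon)dn\big)^{1/3}.$$
For large $d$, Theorem 2 and Proposition 1 provide a local $\sigma$ with $\mathbb E\,\mathcal E_{W'}(\sigma)\ge(P_*-\tau)s(W')$. By (13),
$$\epsilon\ge\frac{2(P_*-\tau)(1-10\tau)^{3/2}}{\sqrt{(1+\epsilon)d}}-o(1).$$
Since $\tau$ is arbitrary, the claim follows. $\square$

### 6.4 Comparison with previous bounds

The table lists leading constants as $d\to\infty$.

| Statement | Earlier | This paper |
|---|---|---|
| $h\le d/2-c\sqrt d$ for all large regular graphs | $0.133$ [2] | $P_*\approx0.763$, optimal |
| The same, for locally tree-like graphs | $2/\pi$ [18]; $P_*$ without overlap gap [8] | included above |
| $\lambda_{\rm c}\le c\sqrt d$ for random regular graphs | $1.596$ [6] | $2P_*\approx1.526$, optimal |

For balanced cuts, Theorem 1(3) reduces to the result of [7]. Its new content is the sharp control of unbalanced cuts. Theorem 1(2) has the form of Shearer's bound for triangle-free graphs [23], with the optimal constant under a stronger assumption on odd cycles.

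A condition such as $n\ge\Delta^C$ is necessary. The incidence graph of a generalized quadrangle is $d$-regular with about $2d^3$ vertices, and its second eigenvalue is $\sqrt{2(d-1)}$. Its bisection width is therefore at least $\frac n2\big(\frac d2-\sqrt{d/2}\big)$, and $1/\sqrt2\approx0.707$ is smaller than $P_*$.

## 7 Generalizations and conclusion

Three questions remain open.

The first concerns fixed degree. We do not know whether random regular graphs maximize the bisection width for a given $d$, and our error term for arbitrary graphs is not explicit.

The second concerns the normalization in Corollary 2. If the total weight is free, one must control the difference between the largest and the smallest bisection. Short odd cycles may then help a sparsifier, because our bound on the maximum cut requires their absence.

The third concerns small sets. The sum rule (6) should extend to channels with a biased starting point. We expect the resulting bound to be tight only where the corresponding spin glass has no overlap gap.

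## Appendix A. The optimal channel

Let $\beta>1$, $\zeta=\zeta_\beta$ and $q=q_\beta$. Take $T=q$, $b=\gamma\Phi_x$ and $u=\Phi_{xx}$. By (F2), these functions have the regularity required in Definition 2, and $u\ge0$.

Itô's formula and (1) give $d\Phi_x(t,X_t)=u\,dB_t$. Since $\Phi_x(0,0)=0$, we have $M_t=\Phi_x(t,X_t)\in[-1,1]$. By (F2) and (F3), $\mathbb EM_t^2=t$ on $[0,q]$. Differentiating gives $\mathbb Eu(t,X_t)^2=1$ on $[0,q]$, so the channel is admissible.

Two further applications of Itô's formula give
$$\mathbb E\,\Phi(q,X_q)=\Phi(0,0)+\frac12\int_0^qt\gamma\,dt,\qquad \mathbb E\,X_qM_q=\phi+\int_0^qt\gamma\,dt .$$
On $[q,1]$ we have $\gamma=\beta$, so $\Phi(q,x)=\beta^{-1}\log(2\cosh\beta x)+\beta(1-q)/2$. Hence $M_q=\tanh\beta X_q$, and
$$\Phi(q,X_q)\le X_qM_q+\beta^{-1}\log2+\beta(1-q)/2 .$$
Substituting into $P_\beta=\Phi(0,0)-\frac12\int_0^1t\gamma\,dt$ yields
$$P_\beta\le\phi+\frac\beta4(1-q)^2+\frac{\log2}\beta .$$
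Finally, $u(q,X_q)=\beta(1-M_q^2)$, so $\beta(1-q)=\mathbb Eu(q,X_q)\le1$. Therefore $P_*\le P_\beta\le\phi+1/\beta$. This proves Proposition 1.

We turn to (11). Admissibility at $t=0$ gives $\Phi_{xx}(0,0)=1$. The function $w=\Phi_{xxx}$ satisfies
$$w_t+\tfrac12w_{xx}+\gamma\Phi_xw_x+3\gamma\Phi_{xx}w=0,$$
with $w(t,0)=0$ and $w(1,x)\le0$ for $x\ge0$. Start the diffusion $X$ at $x>0$, and let $\tau$ be the smaller of $1$ and its hitting time of $0$. The Feynman–Kac formula gives
$$w(0,x)=\mathbb E\Big[w(\tau,X_\tau)\exp\int_0^\tau3\gamma\Phi_{xx}(t,X_t)\,dt\Big]\le0 .$$
By symmetry, $\Phi_{xx}(0,x)\le1$ for all $x$. Since $\Phi_x(0,0)=0$, (11) follows.

## Appendix B. Positivity of the walk correlations

We prove Lemma 2. Write $Q=Q^a$ and $g_i^N(r)=\sum_{\ell<N}[Q^\ell]_{ir}$. Then $g_i^N$ has total mass $N$, and $g_i^N=\mathbf 1_{\{i\}}+\sum_kQ_{ik}g_k^{N-1}$.

For point 1, define the non-negative vectors
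$$x=\mathbf 1_{\{i\}}+\sum_{k\ne j}Q_{ik}g_k^{L-2},\qquad z=\mathbf 1_{\{j\}}+\sum_{k\ne i}Q_{jk}g_k^{L-2}.$$
Each has total mass at least $1+(L-2)(1-Q_*)$. Separating the walks from $i$ according to whether their first step goes to $j$, and using $g_j^{L-1}\ge z$, we get $g_i^L\ge x+Q_{ij}z$. Likewise $g_j^L\ge Q_{ji}x+z$. By Cauchy–Schwarz, coordinate by coordinate,
$$\sqrt{g_i^Lg_j^L}\ \ge\ \sqrt{Q_{ji}}\;x+\sqrt{Q_{ij}}\;z .$$
Sum over the coordinates and divide by $L$.

For point 2, the bound $Q_{ij}\le A^2\bar Q_{ij}$ is immediate. It implies $f_i^{a,L}\le A^L\bar f_i^L$ in every coordinate.

For point 3, let $v=\sum_j\bar Q_{ij}\bar f_j^L$. The left side of the claim is $|v|^2$. Put $c=\sqrt{(L+1)/L}$. Jensen's inequality gives
$$v(r)^2\le\frac1L\sum_{\ell=1}^L[\bar Q^\ell]_{ir}\le c^2\,\bar f_i^{L+1}(r)^2 .$$
Also $\bar f_j^L\le c\,\bar f_j^{L+1}$ in every coordinate. Hence
$$|v|^2=\sum_j\bar Q_{ij}\;v\cdot\bar f_j^L\le c^2\sum_j\bar Q_{ij}\bar\rho_{ij}^{L+1},$$
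and $c^2\le2$. $\square$

## Appendix C. Increments of the interpolation: standard ensemble

We prove (9). Implicit constants depend only on $\alpha_0$. Let $\langle\cdot\rangle$ be the Gibbs average on $\mathcal Y_\alpha$ for the terms common to $H_t$ and $H_{t+1}$, and let $R$ be the overlap of two independent samples. With $(i,j)=(i_{t+1},j_{t+1})$ and $V=\pm\beta y_iy_j/\sqrt d$,
$$\psi(t+1)-\psi(t)=\mathbb E\log\langle e^V\rangle-\mathbb E\log\big\langle e^{\beta H^{(t+1)}(y)/\sqrt m}\big\rangle .\tag{14}$$

*The edge term.* Let $w_k$ be the fraction of the $2(m-t)$ free sockets that belong to vertex $k$, and put $\Delta_t=\sum_k|w_k-1/n|$. Given the first $t$ edges, the law of $(i,j)$ is within total variation distance $1/(2m-2t)$ of $w\otimes w$. Replacing it by $w\otimes w$ costs $O(\beta d^{-1/2}/(m-t))$. Taylor's formula gives
$$\log\langle e^V\rangle=\langle V\rangle+\tfrac12\big(\langle V^2\rangle-\langle V\rangle^2\big)+O(\beta^3d^{-3/2}).$$
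Averaged under $w\otimes w$, the two main terms become
$$\pm\frac\beta{\sqrt d}\Big\langle\Big(\sum_kw_ky_k\Big)^2\Big\rangle+\frac{\beta^2}{2d}\Big\langle\Big(\sum_kw_ky_k^2\Big)^2-\Big(\sum_kw_ky_ky_k'\Big)^2\Big\rangle .$$
The three inner sums equal $0$, $1$ and $R$ respectively, up to $O(\Delta_t)$. The expression therefore equals
$$\frac{\beta^2}{2d}\big(1-\langle R^2\rangle\big)+O\Big(\frac{\beta\Delta_t^2}{\sqrt d}+\frac{\beta^2\Delta_t}d\Big).$$

*The Gaussian term.* Let $\langle\cdot\rangle_z$ be the Gibbs average tilted by $e^{\beta\sqrt z\,H^{(t+1)}}$. Gaussian integration by parts shows that
$$\frac d{dz}\,\mathbb E\log\big\langle e^{\beta\sqrt z\,H^{(t+1)}}\big\rangle=\frac{\beta^2n}4\big(1-\mathbb E\langle R^2\rangle_z\big),\qquad \frac d{dz}\,\mathbb E\langle R^2\rangle_z=O(\beta^2n).$$
Integrating up to $z=1/m$, the last term of (14) equals $\frac{\beta^2}{2d}(1-\mathbb E\langle R^2\rangle)+O(\beta^4/d^2)$. The main terms in (14) cancel.

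*Summation.* The free sockets form a uniformly random set, so $\mathrm{Var}\,w_k\le1/(2n(m-t))$. Hence $\mathbb E\Delta_t^2\le\min\{4,\,n/(2m-2t)\}$. It follows that $\sum_t\mathbb E\Delta_t^2=O(n\log d)$ and $\sum_t\mathbb E\Delta_t=O(n\sqrt d)$. Altogether,
$$|\psi(m)-\psi(0)|=O\Big(n\,\frac{\beta\log d+\beta^2+\beta^3}{\sqrt d}+\frac{n\beta^4}d\Big).$$
For $\beta=d^{1/6}$ this is (9).

## Appendix D. Small sets

Fix $S$ with $|S|=\alpha n\le\alpha_0n$. Put $k=d|S|$, $N=dn$, $J=e(S)$ and $p_j=\mathbb P(J=j)$. Counting pairings gives, for $0\le j\le k/2$,
$$(j+1)p_{j+1}=c(j)\,p_j,\qquad c(j)=\frac{(k-2j)(k-2j-1)}{2(N-2k+2j+2)} .$$
Thus $\mathbb E[Je^{\theta J}]=e^\theta\,\mathbb E[c(J)e^{\theta J}]$, and $\mathbb Ec(J)=\mathbb EJ=:\lambda$.

The function $c$ is non-increasing. By Chebyshev's association inequality, the derivative of $\log\mathbb Ee^{\theta J}$ is at most $\lambda e^\theta$ for $\theta\ge0$, and at least $\lambda e^\theta$ for $\theta\le0$. So $\log\mathbb Ee^{\theta J}\le\lambda(e^\theta-1)$ for all real $\theta$, a known property of ultra log-concave laws [3]. The Poisson tail bounds follow:
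$$\mathbb P(|J-\lambda|\ge x)\le2\exp\Big(-\frac x2\log\big(1+x/\lambda\big)\Big).$$

Here $\lambda=k(k-1)/(2N-2)$, so $0\le\alpha^2dn/2-\lambda\le\alpha/2$. Take $x=\sqrt d\,|S|/4$, so that $x/\lambda\ge1/(2\alpha\sqrt d)$. The function $z\mapsto z\log(1+1/(2\alpha z))$ is increasing, and $\sqrt d\ge32$. The probability is therefore at most
$$2(64\alpha)^{4|S|}\le2(\alpha/e)^{2|S|}.$$
There are at most $(e/\alpha)^{|S|}$ sets of this size. The total failure probability is at most $2\sum_{1\le\ell\le\alpha_0n}(\ell/en)^\ell$, which tends to zero. Outside the failure event, (8) is at most $\sqrt d+2/n$ in absolute value for every such $S$.
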